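\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\av}{\operatorname{av}}

\title{Square-tiled fibers of hyperbolic $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed hyperbolic $3$--manifold has a finite cover that fibers over the circle with a monodromy whose Veech group is an arithmetic lattice. The stretch factor is a power of the golden ratio. Such virtual fibers exist for every suspension flow, and they project to a dense subset of every fibered face.
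\end{abstract}

\maketitle

\section{Introduction}

A pseudo-Anosov homeomorphism $f\colon S\to S$ is affine for the flat structure $(X,q)$ built from its invariant foliations. The derivatives of all the orientation preserving affine homeomorphisms of $(X,q)$ form a Fuchsian group, the {\em Veech group} of $f$. When this group is virtually cyclic, $f$ is called {\em lonely}. At the other extreme, $(X,q)$ may be {\em square-tiled} after a linear change of coordinates. The Veech group is then an arithmetic lattice \cite{GJ}, and $f$ represents a closed geodesic on a Teichm\"uller curve. Lonely homeomorphisms are expected to be generic, although none is known on a closed surface; see \cite{HMSZ,LRRSV}.

Leininger, Rafi, Rouse, Shinkle and Verberne \cite{LRRSV} asked how Veech groups vary among the fibers of one hyperbolic $3$--manifold. Using work of Hubert--Lanneau \cite{HL} and assuming Lehmer's Conjecture, they showed that the fibers whose Veech groups contain a parabolic form a discrete subset of each fibered face. Since every closed hyperbolic $3$--manifold is virtually fibered \cite{Agol08,Agol13}, one can ask whether the manifold itself is ever an obstruction to a large Veech group.

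\begin{question}\label{Q:main}
Is there a closed hyperbolic $3$--manifold all of whose virtual fibers are lonely, or at least have Veech groups without parabolics?
\end{question}

We show that the answer is `no', and that the largest kind of Veech group always occurs. Throughout the paper,
\[ \mu=\tfrac{3+\sqrt5}{2} \]
is the square of the golden ratio.

\newcommand{\TMain}{Every closed hyperbolic $3$--manifold has a finite cover that fibers over the circle so that the stretch factor of the monodromy is a power of $\mu$. The fiber is square-tiled, and its Veech group is an arithmetic lattice.}
\begin{theorem}\label{T:main}
\TMain
\end{theorem}

The monodromy is in fact a lift of a power of the three-strand braid $\sigma_1\sigma_2^{-1}$ through a branched cover of the sphere; see \S\ref{S:example}. Thus one pseudo-Anosov braid accounts for a virtual fibration of every closed hyperbolic $3$--manifold.

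We can also prescribe the flow and, approximately, the homology class. Let $F$ be a fibered face of $M$. A cross section of the suspension flow in a finite cover pushes forward to a class in $H_2(M)\cong H^1(M)$, which determines a point of $F$. Call this point {\em virtually square-tiled} if the section can be taken connected, with stretch factor a power of $\mu$.

\newcommand{\TDense}{If $F$ is a fibered face of a closed, orientable, hyperbolic $3$--manifold, then the virtually square-tiled points are dense in $F$.}
\begin{theorem}\label{T:dense}
\TDense
\end{theorem}

So the discreteness in \cite{LRRSV} turns into density once finite covers are allowed. Our results do not decide whether lonely pseudo-Anosov homeomorphisms exist, and the proof gives no bound on the degree of the cover.

Finite covers were already known to be flexible in other respects. They have arbitrarily many fibered faces, by Agol \cite{Agol08}. They detect homological eigenvalues off the unit circle, by Liu \cite{Liu}. They map with nonzero degree onto any closed oriented $3$--manifold, by Sun \cite{Sun}. The new difficulty in Theorem~\ref{T:main} is that a stretch factor must take an exact value. Lifting a given fibration only raises its stretch factor to a power, so the fibration has to change along with the cover.

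The proof has three steps. In \S\ref{S:one orbit} we find a cover containing a transverse surface that meets every orbit but one. In \S\ref{S:transfer} we cut further covers along this surface. Stretch factors then become spectral radii of linear maps attached to a finite graph, and we extract an irreducible, self-dual piece of these maps. In \S\ref{S:closing} we glue integral local eigenvectors into a global one on a finite cover of the graph.

Several ideas are borrowed. Using lattice points in a cone to realize a Perron number goes back to Lind \cite{Lind}; see also Thurston \cite{Th}. Solving gluing equations by means of a measure is familiar from Kahn--Markovic \cite{KM} and Agol \cite{Agol13}. Liu \cite{Liu} used covers to control the extreme homology directions of a suspension flow. The linear maps of \S\ref{S:transfer} are defined in the same way as the Gassner representation of a string link \cite{KLW}.

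\section{Definitions and background}

\subsection{Fibered \texorpdfstring{$3$}{3}--manifolds}\label{S:fibered}
Let $M$ be the mapping torus of an orientation preserving pseudo-Anosov homeomorphism of a closed orientable surface $S$, with its suspension flow. Finite covers of $M$ are connected and carry the lifted flow, and a cohomology class and its pullback have the same name. The following is due to Fried \cite{Fr1,Fr2}.

\begin{theorem}\label{T:Fried}
The classes in $H^1(M;\R)$ that are positive on every closed orbit form the open cone $\cC$ on a fibered face $F$. A primitive integral class $\alpha\in\cC$ is dual to a connected cross section with pseudo-Anosov first return map $f_\alpha$. The function $\log\lambda(f_\alpha)$ extends to a continuous convex function $\fh\colon\cC\to\R_+$, which is homogeneous of degree $-1$ and tends to infinity at $\partial\cC$.
\end{theorem}

Here $\lambda$ denotes the stretch factor. For a finite cover $M'\to M$, let $\av\colon H^1(M';\R)\to H^1(M;\R)$ be the transfer divided by the degree. The transfer is Poincar\'e dual to the pushforward of surfaces. Since $\fh$ is convex and unchanged by pullback, averaging over the deck group of a regular cover gives
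\begin{equation}\label{E:average}
\fh(\av\alpha)\le\fh(\alpha)
\end{equation}
for every $\alpha$ in the cone of $M'$.

Fix a Markov partition of $S$ whose rectangles have their sides in singular leaves. Its transition graph $\Phi$ maps to $M$. It is strongly connected, and its directed cycles generate $H_1(M;\Z)$. Each directed cycle is homotopic to a multiple of a closed orbit, and each nonsingular closed orbit comes from exactly one cycle. For $\theta\in H^1(M;\CC)$, represent $\theta$ by a cocycle on $\Phi$, and let $A_\theta$ be the transition matrix with edge weights $e^{-\theta}$. For real $\theta$, let $r(\theta)$ be its spectral radius. Then
\[ r(\theta)=1\quad\Longleftrightarrow\quad\theta\in\cC\text{ and }\fh(\theta)=1; \]
see \cite{Fr2,Mc}. For such $\theta$, the Perron--Frobenius eigenvectors define twisted transverse measures $\nu^u$ and $\nu^s$ on the weak unstable and stable foliations. They have full support and no atoms, and take values in the flat line bundles with holonomy $e^{-\theta}$ and $e^{\theta}$, respectively.

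Let $\widehat M\to M$ be the double cover, branched along the odd-pronged orbits, that orients the unstable foliation of $S$. It may be disconnected. A hat denotes a preimage in $\widehat M$, and a superscript $-$ denotes the $(-1)$--eigenspace of the covering involution.

\begin{lemma}\label{L:twisted}
Suppose $\theta\in H^1(M;\CC)$ and $r(\operatorname{Re}\theta)\le1$. Then $H_1(\widehat M;e^{-\theta})^-$ has dimension at most one. It vanishes unless $r(\operatorname{Re}\theta)=1$ and the character $e^{-\theta}$ is positive.
\end{lemma}
\begin{proof}
Since $\operatorname{Re}\theta\ne0$, the Wang sequence identifies this space with the coinvariants of the monodromy on $H_1(\widehat S;e^{-\theta})^-$. The train track dual to the partition fills $S$, so the latter space is a subquotient of the space of anti-invariant $1$--chains on the lifted track. The monodromy acts on those chains by $A_\theta$. Hence the dimension is at most the algebraic multiplicity of $1$ as an eigenvalue of $A_\theta$. By the theorems of Perron--Frobenius and Wielandt, this multiplicity is zero unless $r(\operatorname{Re}\theta)=1$ and $e^{-\theta}$ is positive on every directed cycle, in which case it is one.
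\end{proof}

\subsection{Transverse surfaces}
We use the following case of Mosher's Transverse Surface Theorem \cite{Mosher}; see also Landry--Minsky--Taylor \cite{LMT2}.

\begin{theorem}\label{T:Mosher}
If $u\in H^1(M;\Z)$ is nonnegative on all closed orbits and positive on the singular ones, then $u$ is dual to an embedded surface positively transverse to the flow.
\end{theorem}

The general theorem provides a surface transverse to a dynamic blowup of the singular orbits. In a minimal blowup, the surface meets every blown annulus in a nonempty union of core circles \cite[\S2.2]{LMT1}. Thus $u$ vanishes on every orbit that is blown up, and in our case no blowup is needed.

The space of orbits in the universal cover $\widetilde M$ is a plane with two singular foliations. The next theorem is due to Cooper--Long--Reid \cite{CLR}; see also Fenley \cite{Fenley}.

\begin{theorem}\label{T:CLR}
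Let $\Sigma\subset M$ be a closed connected surface that is transverse to the flow and misses some orbit. Then $\Sigma$ is $\pi_1$--injective and quasi-Fuchsian, and the following hold.
\begin{enumerate}
\item The stable and unstable foliations induced on $\Sigma$ each have a finite, nonzero number of closed leaves. Every infinite ray in any other leaf spirals onto a closed leaf.
\item A lift of $\Sigma$ to $\widetilde M$ projects injectively to the orbit space, onto an open set whose frontier is a union of lines contained in leaves. In particular, this set meets each nonsingular leaf in a connected set.
\end{enumerate}
\end{theorem}

A closed leaf on $\Sigma$ is essential and lies in a weak leaf, so it is homotopic to a nonzero multiple of a closed orbit.

\subsection{Surface subgroups and separability}\label{S:sep}
Let $G=\pi_1M$. Any two points of $\partial G$ are separated by the limit circle of a closed quasi-Fuchsian surface subgroup \cite{KM,BW}. Finitely generated subgroups of $G$ are separable \cite{Agol13}. By \cite{Min}, so are products of two quasiconvex subgroups.

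\section{An example}\label{S:example}

The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ acts on the sphere $(\R^2/\Z^2)/\pm1$, permuting its four cone points. This map is the pseudo-Anosov representative of the braid $\sigma_1\sigma_2^{-1}$, the first example in \cite{LRRSV}, and its stretch factor is $\mu$. By an argument of Franks--Rykken \cite{FR}, every example with this stretch factor comes from it.

\begin{lemma}\label{L:square}
Let $f$ be a pseudo-Anosov homeomorphism of a closed surface, with flat structure $(X,q)$ and stretch factor $\mu^k$. Then $f$ is a lift of $(\sigma_1\sigma_2^{-1})^k$ through a locally affine cover branched only over the four cone points. The Veech group of $f$ is commensurable with a conjugate of ${\rm PSL}_2(\Z)$.
\end{lemma}
\begin{proof}
On the orientation cover write $q=\omega^2$. The classes $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ lie in the anti-invariant cohomology relative to the singular points, where they are eigenvectors for the simple eigenvalues $\mu^{\pm k}$. These eigenvalues are the two roots of a rational quadratic, so the two classes span a rational plane. Hence the relative periods of $\omega$ form a lattice $\Lambda_0\subset\R^2$.

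Let $B=\operatorname{diag}(\mu,\mu^{-1})$. Since $B$ is a rational polynomial in $B^k$, the group $\Lambda=\Lambda_0+B\Lambda_0$ is a $B$--invariant lattice. The ring $\Z[\mu]$ is a principal ideal domain, so $B$ acts by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ in some basis of $\Lambda$. Integrating $\pm\omega$ from a singular point gives the cover $X\to(\R^2/\Lambda)/\pm1$. The last assertion follows from \cite{GJ} applied to the orientation cover, since a finite index subgroup of its affine group commutes with the covering involution.
\end{proof}

\section{A surface that misses one orbit}\label{S:one orbit}

A nonsingular closed orbit is {\em untwisted} if the unstable line field is orientable along it.

\begin{proposition}\label{P:one orbit}
Let $\alpha_0\in\cC$ be primitive and integral. There are an integer $m$, a finite cover $M_1\to M$, an untwisted closed orbit $\gamma\subset M_1$, and a class $v\in H^1(M_1;\Z)$ with $v(\gamma)=1$, such that
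\[ u=\alpha_0-mv \]
vanishes on $\gamma$ and is positive on every other closed orbit. Keeping $m$ fixed, we can make $\av v\in H^1(M;\R)$ arbitrarily small.
\end{proposition}
\begin{proof}
Give $\widetilde M$ the singular Sol metric of $\alpha_0$. It is Gromov hyperbolic, flow lines are geodesics, and a closed orbit $c$ has length $\alpha_0(c)$. Let $\widetilde\gamma$ be a lift of a nonsingular closed orbit. Choose a quasi-Fuchsian surface group $Q<G$ whose limit circle separates the ends of $\widetilde\gamma$. Choose also a $Q$--cocompact neighborhood $\Pi$ of its convex hull, and a continuous $Q$--invariant function $\beta\colon\widetilde M\to[0,1]$ that equals $0$ on the side of $\Pi$ where $\widetilde\gamma$ begins and $1$ on the other side.

Let $g$ be a high even power of the element translating forward along $\widetilde\gamma$, and set $m=\alpha_0(g)$. By the Klein combination theorem, $\langle Q,g\rangle=Q*\langle g\rangle$. The nearest point projection of $\Pi$ to $\widetilde\gamma$ is bounded, so there is $c_0\ge0$ with
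\begin{equation}\label{E:walls}
d(\Pi,g^i\Pi)\ge|i|m-c_0\quad\text{for all }i.
\end{equation}
Fix $R>m+c_0$.

The set $B=\{h\in G: d(\Pi,h\Pi)\le2R\}$ is a finite union of double cosets of $Q$. Those that lie in $Q*\langle g\rangle$, other than $Q$ itself, have reduced representatives $g^{i_1}q_1\cdots q_{k-1}g^{i_k}$. Choose a finite index subgroup $Q_1<Q$ containing none of the $q_j$ that occur, and let $H=Q_1*\langle g\rangle$. Then $H\cap B\subset Q_1\langle g\rangle Q_1$. Since $B-H$ is a finite union of double cosets of $Q_1$, separability gives a finite index subgroup $G_1\supset H$ disjoint from it. Thus $G_1\cap Q=Q_1$ and
\begin{equation}\label{E:close}
h\in G_1,\ d(\Pi,h\Pi)\le2R\quad\Longrightarrow\quad h\in Q_1\langle g\rangle Q_1.
\end{equation}
Let $M_1=\widetilde M/G_1$, and let $\gamma$ be the image of $\widetilde\gamma$. Call the sets $h\Pi$, indexed by $h\in G_1/Q_1$, {\em walls}. For a base point $o$, define
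\[ v(c)=\sum_{h\in G_1/Q_1}\big(\beta(h^{-1}co)-\beta(h^{-1}o)\big),\qquad c\in G_1. \]
This is the class dual to the immersed surface given by $Q_1$. Summing over each $\langle c\rangle$--orbit, we see that $v(c)$ is the signed number of orbits of walls whose limit circles separate the fixed points of $c$.

Let $\ell$ be a lift of a closed orbit $c$ of $M_1$. For each wall separating the ends of $\ell$, choose equivariantly a time at which $\ell$ lies in it, and list these walls in order of their times. A {\em run} is a maximal string of walls whose successive times differ by at most $R$. By \eqref{E:close}, three successive walls of a run can be translated to $qg^i\Pi$, $\Pi$, $q'g^j\Pi$, with $q,q'\in Q_1$ and $i,j\ne0$. Applying \eqref{E:close} to the outer two gives $g^{-i}q^{-1}q'g^j\in Q_1\langle g\rangle Q_1$, so $q=q'$. By induction, the walls of a run have the form $hg^i\Pi$ for a single $h$.

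By \eqref{E:walls}, a run of $k$ walls lasts at least $(k-1)m-c_0$. Together with the gap that follows it, it lasts longer than $km$. So $mv(c)<\alpha_0(c)$ unless some run is infinite. In that case $\ell$ has the same ends as some $h\widetilde\gamma$. Then $c=\gamma$, because distinct closed orbits have no freely homotopic multiples. For $\ell=\widetilde\gamma$ there is a single run, and it consists of the walls $g^i\Pi$. Hence $v(g)=1$. In particular $g$ is primitive in $G_1$, so it represents $\gamma$, and $\gamma$ is untwisted.

Finally, $H$ has infinite index, since $G$ is one-ended. We may therefore take $[G:G_1]$ arbitrarily large without changing $Q_1$ or $g$. This does not change the pushforward of the surface to $M$, so $\av v\to0$.
\end{proof}

Fix these data, and let $\Sigma\subset M_1$ be a transverse surface dual to $u$, given by Theorem~\ref{T:Mosher}.

\begin{corollary}\label{C:surface}
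An orbit that eventually misses $\Sigma$ in forward or backward time is asymptotic to $\gamma$ in that direction, and $\gamma$ is the only orbit disjoint from $\Sigma$. All components of $\Sigma$ are homologous.
\end{corollary}
\begin{proof}
The cycle of $\gamma$ is the only simple directed cycle of the transition graph on which $u$ is not positive. So an infinite path along which $u$ stays bounded eventually follows this cycle. An orbit homoclinic to $\gamma$ gives a different closed path, on which $u$ is positive, so it crosses $\Sigma$.

It follows that the components of $M_1$ cut along $\Sigma$ are products, except for the component $N$ containing $\gamma$. That component is obtained from a collar of its incoming boundary $\partial^-N$ by attaching an untwisted round $1$--handle along two circles homotopic to $\gamma$. These circles are nonseparating because $v(\gamma)=1$. If they lie on different components of $\partial^-N$, then the outgoing boundary $\partial^+N$ is connected. So at least one of $\partial^\pm N$ is connected. They have equally many components, since the other pieces are products. Hence both are connected, and the dual graph of $\Sigma$ is a directed cycle.
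\end{proof}

\section{Transfer maps}\label{S:transfer}

Let $K=\Q(\sqrt5)$, with ring of integers $\cO=\Z[\mu]$. Galois conjugation sends $\mu$ to $\mu^{-1}$. The reason for choosing $\mu$ is that $1-\mu^{-1}$ is a unit of $\cO$.

\subsection{Systems on graphs}
Let $Y$ be a finite, strongly connected, directed graph. If $k$ is the greatest common divisor of the lengths of its directed cycles, then its edges fall into $k$ {\em layers}, which directed paths visit cyclically. A {\em system} on $Y$ consists of finite dimensional $K$--vector spaces $E_e$, one for each edge, and an isomorphism
\[ \bigoplus_{e\text{ into }p}E_e\longrightarrow\bigoplus_{e\text{ out of }p}E_e \]
for each vertex $p$. Together these form an automorphism $T$ of $E=\bigoplus E_e$. Write $\pi_e$ for the projection to $E_e$. For a directed path $w=(e_0,\dots,e_n)$, put $|w|=n$ and
\[ T_w=\pi_{e_n}T\cdots\pi_{e_1}T\pi_{e_0}. \]
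The $T_w$ span the algebra generated by $T$ and the projections. We view $E$ as a module over this algebra, so its composition factors are again systems.

A system has a Galois conjugate, and a dual on which the automorphism is $(T^\top)^{-1}$. It also pulls back to covers of $Y$. A {\em weight} is an operator $W=\sum W_e\pi_e$ with all $W_e$ real and positive. We use $K\subset\R$ to speak of eigenvalues.

Now let $M'$ be a finite cover of $M_1$. Let $Y$ be the dual graph of the preimage of $\Sigma$, directed by the flow. Its edges are surfaces $\Sigma_e$ and its vertices are pieces $N_p$. A cochain $b=(b_e)$ on $Y$ defines a class in $H^1(M')$, and the constant cochain $1$ defines $u$. Let $\cL$ be the rank one local system over $K$ with holonomy $\mu^{-v}$, and set
\[ E_e=H_1(\widehat\Sigma_e;\cL)^-. \]

\begin{lemma}\label{L:system}
The inclusions $\partial^\pm\widehat N_p\to\widehat N_p$ induce isomorphisms on homology with coefficients in $\cL$, and so define a system $E=E(M')$ on $Y$. The conjugate of $E$ is isomorphic to its dual. The eigenvalues of $T$ on $E(M_1)$ are algebraic units.
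\end{lemma}
\begin{proof}
The manifold $\widehat N_p$ is obtained from a collar of either $\partial^-\widehat N_p$ or $\partial^+\widehat N_p$ by attaching untwisted round $1$--handles, one for each closed orbit over $\gamma$ that it contains. Up to a shift in degree, the relative homology is therefore the twisted homology of these circles. It vanishes because their holonomies are $\mu^{-j}$ with $j\ge1$.

When $M'=M_1$ we have $j=1$, so the relative homology vanishes over $\cO$. Then $T^{\pm1}$ preserve a finitely generated $\cO$--module that spans $E$, which gives the last assertion. Finally, the conjugate of $\cL$ is its dual. The intersection pairings on the $\widehat\Sigma_e$ are perfect, and $T$ preserves their sum by Poincar\'e--Lefschetz duality in $\widehat N_p$.
\end{proof}

\begin{lemma}\label{L:spectrum}
Let $W_e=e^{-b_e}$ be a weight on $Y$. There is a unique $s\in\R$ such that $\theta=v\log\mu+b+su$ lies in the cone of $M'$ and $\fh(\theta)=1$. The spectral radius of $WT$ on $E$ is $e^s$, and it is an algebraically simple eigenvalue. If $Y$ has $k$ layers, then the eigenvalues of modulus $e^s$ are the numbers $\zeta e^s$ with $\zeta^k=1$.
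\end{lemma}
\begin{proof}
The class $u$ is represented on the transition graph by a nonzero, nonnegative cocycle. So $r(v\log\mu+b+su)$ is strictly decreasing in $s$, and it tends to infinity as $s\to-\infty$. As $s\to\infty$ only the disjoint cycles over $\gamma$ survive. Their weights are less than $1$, so the limit is less than $1$. This gives $s$.

By Theorem~\ref{T:CLR}, each $\Sigma_e$ has a closed leaf. The class $u$ vanishes on it, so it is homotopic to a nonzero multiple of an orbit over $\gamma$. Hence $H_0(\widehat\Sigma_e;\cL)=0$. For $z\in\CC$, the Mayer--Vietoris sequence now gives
\[ \dim\ker(e^z-WT)=\dim H_1\big(\widehat M';e^{-(v\log\mu+b+zu)}\big)^-. \]
By Lemma~\ref{L:twisted}, an eigenvalue of modulus at least $e^s$ has geometric multiplicity one and equals $\zeta e^s$, where the character $\zeta^u$ is trivial. That condition says $\zeta^k=1$.

The restrictions of $\nu^u$ and $\nu^s$ to the surfaces $\widehat\Sigma_e$ are twisted $1$--cycles. They are right and left eigenvectors for $e^s$. Their intersection number is an area, so it is positive, and $e^s$ is algebraically simple. Multiplying successive layers by powers of $\zeta$ conjugates $WT$ to $\zeta WT$, so all the numbers $\zeta e^s$ occur.
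\end{proof}

For $W=1$, write $\rho=e^s$, and let $x^0=[\nu^u]$ and $y^0=[\nu^s]$ be the right and left eigenvectors. They are pulled back from $M_1$, and $\rho$ does not depend on $M'$.

For $w=(e_0,\dots,e_n)$, let $Z_w\subset\Sigma_{e_n}$ be the set of points whose backward orbits cross $\Sigma_{e_{n-1}},\dots,\Sigma_{e_0}$ in succession. The points of $\partial^+N_p$ that do not flow back to $\partial^-N_p$ form a union of closed unstable leaves. Hence $Z_w$ is open and is a union of unstable leaves. Given a union of unstable leaves in $\partial^-N_p$, restrict $\nu^u$ to its forward flow in $N_p$. The result is a twisted $2$--chain, whose boundary is its outgoing part minus its incoming part. By induction,
\begin{equation}\label{E:itinerary}
T_wx^0=\rho^{|w|}\,[\nu^u|_{Z_w}].
\end{equation}
In particular, $\langle y^0,T_wx^0\rangle$ is a positive multiple of the area of $Z_w$.

\subsection{The leading composition factor}
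Fix a nested sequence of regular finite covers $M_j\to M_1$ whose groups $G_j$ have trivial intersection. Vectors in $E(M_1)$ and in its dual pull back to each $M_j$, compatibly with $T$.

\begin{lemma}\label{L:reach}
Let $x\in E(M_1)\otimes\CC$ and $y\in E(M_1)^*\otimes\CC$ be nonzero. For all large $j$, the dual graph of $M_j$ is not a cycle, and it contains directed paths $w$ and $w'$ with
\[ \langle y,T_wx^0\rangle\ne0\quad\text{and}\quad\langle y^0,T_{w'}x\rangle\ne0. \]
\end{lemma}
\begin{proof}
We find $w$; reversing the flow gives $w'$. The idea is to find a band of unstable leaves that detects $y$, and then to isolate it by an itinerary.

View $y$ as a twisted cohomology class, and take a component of $\widehat\Sigma$ on which it is nonzero. On the universal cover of this component, $y=d\eta$, and deck transformations act on $\eta$ by affine maps of $\CC$. The product of $d\eta$ with the lift of $\nu^u$ is invariant.

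Let $h$ translate along the lift of a closed leaf, in the direction in which nearby leaves spiral onto it. Under negative powers of $h$, a band of nearby leaves crosses a fixed transversal in shorter and shorter arcs, so its measure tends to zero. Thus $h$ expands $\nu^u$ and contracts $d\eta$. It follows that along any ray spiraling onto this leaf, $\eta$ converges geometrically to the fixed point of the affine map of $h$.

For a leaf $\ell$ that is neither singular nor the lift of a closed leaf, let $I(\ell)$ be the difference of the limits of $\eta$ at its two ends. This is locally constant in $\ell$. Suppose that $I$ vanishes identically. Then adjacent prongs of a singular leaf give the same limit, by comparison with nearby leaves. Assign to each point the limit along its leaf, using the fixed point above for lifts of closed leaves. This function is locally constant and equivariant. Its constant value is fixed by all the affine maps, so $y=0$, a contradiction.

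We can therefore choose an embedded band $B\cong\R\times[0,1]$ of unstable leaves, in a component $\Sigma_0$ of $\Sigma$, on whose lifts $I$ is constant and nonzero. For any union of leaves $Z\subset B$ of positive measure,
\begin{equation}\label{E:band}
\langle y,[\nu^u|_Z]\rangle\ne0,
\end{equation}
since the two lifts of $Z$ to $\widehat\Sigma$ contribute equally. The weak unstable leaf of $\gamma$ is dense, so after shrinking $B$ we may assume that it contains both boundary leaves of $B$.

Lift to $\widetilde B\subset\widetilde\Sigma_0\subset\widetilde M$. The boundary leaves lie in two weak unstable planes, each consisting of orbits backward asymptotic to a lift of $\gamma$. The components of the preimage of $\Sigma$ have integer levels, which increase by one at each crossing, and the two planes miss all components of sufficiently low level. Choose a point of $\widetilde B$ that does not lie over the weak unstable leaf of $\gamma$. By Corollary~\ref{C:surface}, its backward orbit meets such a low component $\widetilde\Sigma_1$, say at its $n$th crossing. Then $\widetilde\Sigma_1$ lies between the two planes. By Theorem~\ref{T:CLR}(2), the part of $\widetilde\Sigma_0$ between these planes is $\widetilde B$. So the points of $\widetilde\Sigma_0$ whose backward orbits meet $\widetilde\Sigma_1$ form a nonempty open union of leaves in $\widetilde B$. Let $Z\subset B$ be its image.

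Let $w_j$ be the itinerary in $M_j$ of the chosen orbit segment from $\widetilde\Sigma_1$ to $\widetilde\Sigma_0$, and let $Z_j\subset\Sigma_0$ be the image of $Z_{w_j}$. These sets decrease, and we claim that their intersection is $Z$. Let $Q^i<G_1$ be the stabilizer of $\widetilde\Sigma_i$. Lift a point of $\bigcap Z_j$ to $\widetilde\Sigma_0$, and write its $n$th backward crossing as $h\widetilde\Sigma_1$. Then $h\in Q^0Q^1G_j$ for every $j$. By \S\ref{S:sep}, $h\in Q^0Q^1$, so the point lies in $Z$.

Since $M_j$ is regular, the map $Z_{w_j}\to Z_j$ has constant degree. By \eqref{E:itinerary}, $\langle y,T_{w_j}x^0\rangle$ is a positive multiple of $\langle y,[\nu^u|_{Z_j}]\rangle$, and the latter converges to the nonzero number in \eqref{E:band}. Finally, if the dual graph of $M_j$ is a cycle, then $Z_j$ has full measure in $\Sigma_0$. This fails for large $j$.
\end{proof}

\begin{proposition}\label{P:factor}
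There is a finite cover $M'\to M_1$, whose dual graph $Y$ is not a cycle, such that the composition factor $P$ of $E(M')$ having $\rho$ as an eigenvalue satisfies the following.
\begin{enumerate}[{\rm(P1)}]
\item $P$ is absolutely irreducible.
\item The conjugate of $P$ is isomorphic to its dual.
\item $\rho$ is a positive algebraic unit.
\item $P$ has right and left $\rho$--eigenvectors $x^0,y^0$ with $\langle y^0,T_wx^0\rangle\ge0$ for every directed path $w$, and with strict inequality when $w$ is a single edge.
\item On every finite connected cover of $Y$, say with $k$ layers, $\rho^k$ is a simple eigenvalue of $T^k$ on each layer, and all other eigenvalues have smaller modulus.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $p(t)$ be the minimal polynomial of $\rho$ over $K$, and let $\bar p(t)$ be its conjugate. Let $\mathcal R$ consist of the roots of $p$ and the reciprocals of the roots of $\bar p$. By Lemmas~\ref{L:system} and~\ref{L:spectrum}, each $\sigma\in\mathcal R$ is a simple eigenvalue of $T$ in every finite cover of $M_1$. Its right and left eigenvectors are therefore pulled back from $M_1$. Apply Lemma~\ref{L:reach} to these finitely many vectors, and take $M'=M_j$ for a large $j$.

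The spectral projection $\Pi_\sigma$ has rank one and is a polynomial in $T$. By the choice of $M'$, there are paths $w,w'$ for which $\Pi_\rho T_{w'}\Pi_\sigma T_w\Pi_\rho$ is a nonzero multiple of $\Pi_\rho$. So the composition factor of $E\otimes\CC$ that has the eigenvalue $\rho$ has every $\sigma\in\mathcal R$ as an eigenvalue.

Now $P\otimes\CC$ is a direct sum of conjugates of that factor under $\operatorname{Aut}(\CC/K)$, and each summand has a root of $p$ as an eigenvalue. These eigenvalues are simple, so there is only one summand. This is (P1). The conjugate of the dual of $P$ is also a composition factor of $E$, and it has an eigenvalue in $\mathcal R$. It must be $P$, which is (P2).

Property (P3) is part of Lemma~\ref{L:system}. Up to a positive constant, $\langle y^0,T_wx^0\rangle$ is the trace of $\Pi_\rho T_w$, and this trace is the same on $E$ and on $P$. So (P4) follows from \eqref{E:itinerary}. A finite connected cover of $Y$ determines a cover of $M'$, whose system is the pullback of $E$. Lemma~\ref{L:spectrum} for that cover gives (P5).
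\end{proof}

\section{Closing up}\label{S:closing}

This section uses no $3$--dimensional topology. We prove the following.

\begin{theorem}\label{T:closing}
Let $P$ be a system satisfying {\rm(P1)--(P5)} on a graph $Y$ that is not a cycle. Then there are a finite connected cover $Y'\to Y$ and a weight $W$ on $Y'$, with all $W_e\in\mu^{\Z}$, such that $WT$ has spectral radius exactly $1$ on the pullback of $P$.
\end{theorem}

With arbitrary positive weights the spectral radius is easy to adjust. We show that the resulting real solutions are plentiful enough to force an integral one.

\subsection{Cones}
Let $V_e=P_e\otimes_K\R$. Let $C_e\subset V_e$ be the interior of the convex cone generated by the vectors $T_wx^0$ with $w$ ending at $e$. Let $D_e\subset V_e^*$ be the interior of the cone generated by the $T_w^\top y^0$ with $w$ starting at $e$. These cones are nonempty by (P1). They pair nonnegatively by (P4), so their closures contain no lines. Write $C=\prod C_e$ and $D=\prod D_e$. Then $TC\subset C$ and $T^\top D\subset D$.

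Since $Tx^0=\rho x^0$, each generator with $|w|=n$ is a positive combination of generators with $|w|=n+1$. Hence $x^0\in C$, and for all large $n$ a given point of $C_e$ can be written as
\begin{equation}\label{E:expand}
\sum_{|w|=n}t_wT_wx^0,\qquad t_w>0,
\end{equation}
where the vectors in the sum span $V_e$. The same holds for $D_e$ and $y^0$.

Now work on a finite connected cover with $k$ layers. The functional $y^0$ is positive on $\overline C-\{0\}$. By (P5), a high power of $T^k$ sends the nonzero points of the closed cone of a layer into its interior. The same power of $(WT)^k$ then does so for any weight $W$. The Perron--Frobenius theorem for cones \cite{Van} shows that the spectral radius $\rho(W)$ of $WT$ is a simple eigenvalue, and that there are $x\in C$ and $y\in D$ with
\begin{equation}\label{E:closed}
WTx=\rho(W)x,\qquad WT^\top y=\rho(W)y.
\end{equation}
No other eigenvalue has an eigenvector in $C$.

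Let $\widetilde Y$ be the universal cover of $Y$. The {\em side inputs} of a directed path $(e_0,\dots,e_n)$ in $\widetilde Y$ are the other edges entering its interior vertices. Vectors placed on the side inputs contribute to $V_{e_n}$ by applying $T$ along the path.

\begin{lemma}\label{L:mixing}
For every sufficiently long directed path, the contributions of the side inputs fill out $V_{e_n}$. Moreover, $\rho^{-|w|}T_w\to0$ as $|w|\to\infty$. The same statements hold for $T^\top$ with all directions reversed.
\end{lemma}
\begin{proof}
Let $\mathcal Z_n$ be the set of $\xi\in V^*$ such that each of $\xi,T^\top\xi,\dots,(T^\top)^n\xi$ is supported on a single edge. These are decreasing finite unions of subspaces, so they stabilize at a set $\mathcal Z$. The invertible map $T^\top$ sends $\mathcal Z$ into itself, and hence permutes its maximal subspaces.

Suppose $\mathcal Z\ne0$. Its span is a submodule, so it is $V^*$. Some maximal subspace therefore contains a vector $\xi$ with $\langle\xi,x^0\rangle\ne0$. Iterating a power of $T^\top$ that preserves this subspace and using (P5), we find that it contains the restriction of $y^0$ to a layer. Applying $T^\top$, the restriction of $y^0$ to every layer lies in $\mathcal Z$. By (P4), each layer is then a single edge, so $Y$ is a cycle. This contradiction shows that $\mathcal Z_n=0$ for some $n$. A functional on $V_{e_n}$ that annihilates all side contributions lies in $\mathcal Z_n$, which proves the first assertion.

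For a path $w$ of this length, $\rho^nx^0_{e_n}-T_wx^0$ is the contribution of interior points of the cones on the side inputs. By surjectivity it lies in $C_{e_n}$. So $T_wx^0\le(1-\epsilon)\rho^nx^0_{e_n}$ in the order defined by the closed cone, for some $\epsilon>0$ independent of $w$. Iterating gives the second assertion, since order intervals are bounded. The argument for $T^\top$ is symmetric.
\end{proof}

\subsection{Real solutions}
By (P2), the two real embeddings of $K$ identify
\[ U_e:=P_e\otimes_\Q\R=V_e\oplus V_e^*, \]
with $T$ acting as $T\oplus(T^\top)^{-1}$. We call points of $U_e$ {\em states}, and points of $\Omega_e=C_e\times D_e$ {\em positive} states. The group $\R_+$ acts on states by $t\cdot(x,y)=(tx,t^{-1}y)$. For $t=\mu$ this is multiplication by $\mu\in K$. The states $t\cdot(x^0_e,y^0_e)$ are called {\em standard}.

A {\em solution at a vertex} $p$ assigns a state to each edge end at $p$, so that $T$ takes the incoming states to the outgoing ones. These solutions form a vector space $H_p$. The incoming vectors $x$ together with the outgoing vectors $y$ are coordinates on it.

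For a finite subtree $\cT\subset\widetilde Y$, let $H_\cT$ be the space of assignments of states to the edges meeting $\cT$ that are solutions at each vertex of $\cT$. The {\em legs} of $\cT$ are the edges with exactly one end in $\cT$. A solution is {\em positive} if all its states are.

For a finite connected cover $Y'$, the triples $(W,x,y)$ in \eqref{E:closed} form a connected real analytic manifold $\mathcal M(Y')$. A triple defines a positive solution at each vertex of $Y'$, with incoming vectors $x_e$ and outgoing vectors $y_e$. By \eqref{E:closed}, the states at the two ends of an edge differ by the action of $\rho(W)/W_e$.

\begin{lemma}\label{L:submersion}
Let $h\in H_p$ be positive. There is a finite connected cover $Y'$ such that, for every vertex $p'$ of $Y'$, the map $\mathcal M(Y')\to H_{p'}$ is a submersion somewhere. For some $p'$ over $p$, it is a submersion at a point that maps to $h$.
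\end{lemma}
\begin{proof}
Choose $n$ so that the vectors in \eqref{E:expand}, and their analogues for $D_e$, span for every edge. Take it large enough that the incoming $x$'s and outgoing $y$'s of $h$ have such expansions. Choose a finite cover $Y''$ of girth greater than $2n+4$. Let $Y'$ be a cyclic cover of $Y''$ that multiplies the number of layers by a large integer $d$.

Fix a vertex $p'$. The paths $w$ with $|w|=n$ whose last edge enters $p'$ begin at distinct edges of one layer. Put weights $t_w$ on these edges. Similarly, put weights $t'_w$ on the last edges of the paths with $|w|=n$ whose first edge leaves $p'$. Give all other edges weight $1$.

A circuit through the layers of $Y'$ contains a long unweighted stretch. By (P5), as $d\to\infty$ the normalized power of $T$ along this stretch converges to a rank one map, with image spanned by $x^0$ and kernel given by $y^0$. Simple eigenvectors depend analytically on a matrix. So, with $x$ and $y$ suitably normalized, the coordinates of the solution at $p'$ converge, locally in $C^1$ as functions of $(t,t')$, to
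\[ \Big(\sum t_wT_wx^0\Big)_{e\text{ into }p'}\quad\text{and}\quad\Big(\sum t'_wT_w^\top y^0\Big)_{e\text{ out of }p'}. \]
The limit is a surjective linear map. When $p'$ lies over $p$, it takes the value $h$ at some positive $(t,t')$. The conclusions for $p'$ therefore hold for all large $d$. Up to deck transformations, there is one $p'$ for each vertex of $Y''$, so one $d$ works for all of them.
\end{proof}

For each edge of $Y$, fix a relatively compact open set $O_e\subset\Omega_e$ containing the arc $[1,\mu]\cdot(x^0_e,y^0_e)$.

\begin{lemma}\label{L:tree}
Let $e$ be an edge of $\widetilde Y$, let $p$ be either of its ends, and let $z\in\Omega_e$. There are a finite subtree $\cT\ni p$ having $e$ as a leg, and a positive solution on $\cT$ with value $z$ at $e$, such that for every other leg $e'$:
\begin{enumerate}
\item the state at $e'$ lies in $\mu^\Z\cdot O_{e'}$;
\item the map $H_\cT\to U_e\times U_{e'}$ is onto.
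\end{enumerate}
\end{lemma}
\begin{proof}
By symmetry we may assume that $e$ enters $p$. Write $z=(x,y)$, with $y=\sum_{|w|=n}t_wT_w^\top y^0$ and $t_w>0$. Let $\cT_0$ be spanned by the interior vertices of these paths $w$. Prescribe the vector $x$ on $e$, the vector $x^0$ on the other incoming legs, and the vector $t_wy^0$ on the last edge of $w$. This gives a positive solution on $\cT_0$ with value $z$ at $e$. Up to the action of $\R_+$, the state on an outgoing leg has the form $(x',y^0)$, and the state on an incoming leg other than $e$ has the form $(x^0,y')$.

The standard states $\rho^j\cdot(x^0,y^0)$, where $j$ increases by one along each step of a directed path, form a solution on all of $\widetilde Y$. Beyond an outgoing leg with state $(x',y^0)$, use this solution, and add $(T_w(x'-x^0),0)$ on the last edge of each directed path $w$ that starts at the leg. The result is a solution, and it is positive because $TC\subset C$. By Lemma~\ref{L:mixing}, its distant states tend to standard ones modulo $\R_+$. Extend beyond the incoming legs other than $e$ in the same way, using $T^\top$. Now (1) holds if $\cT$ consists of all vertices on the $p$ side of $e$ within a large distance of $p$.

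For (2), note that a state on one edge always extends to a solution. If the path from $e$ to $e'$ is not directed, then two of its edges both enter or both leave some vertex. States on these two edges can be prescribed independently, and (2) follows. If the path is directed, Lemma~\ref{L:mixing} lets us change $x$ arbitrarily at its last edge while fixing it at the first. It also lets us change $y$ arbitrarily at the first edge while fixing it at the last.
\end{proof}

\subsection{Integral solutions}

\begin{lemma}\label{L:lattice}
There are full $\cO$--lattices $L_e\subset P_e$ such that, for every vertex $p$, the lattice $\Lambda_p\subset H_p$ of solutions with all states in the $L_e$ maps onto $L_e$ for each edge end at $p$.
\end{lemma}
\begin{proof}
Start with arbitrary full lattices $L^0_e$. The assertion can be checked after completing at each prime $\fp$ of $\cO$. For all but finitely many $\fp$, the map $T$ is an automorphism of $\bigoplus L^0_{e,\fp}$, and we keep $L^0_{e,\fp}$.

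For each remaining $\fp$, consider the solutions over $K_\fp$ on the whole tree $\widetilde Y$ whose values all lie in the lattices $L^0_{e,\fp}$. Let $L_{e,\fp}$ be the set of their values at a lift of $e$. These modules have the required surjectivity. It remains to show that they have full rank, that is, that the values of bounded solutions span. We may check this over a finite extension of $K_\fp$ containing $\rho$.

Take $Y'$ as in Lemma~\ref{L:submersion}, and normalize the eigenvector $x(W)$ by $\langle y^0,x(W)\rangle=1$, with $y^0$ scaled to be defined over $K(\rho)$. Since $\rho$ is simple, $\rho(W)$ and $x(W)$ are given near $W=1$ by power series with coefficients in $K(\rho)$. By the implicit function theorem, these series converge near $1$ both over $\R$ and $\fp$--adically. By Lemma~\ref{L:submersion} and analytic continuation, the coefficients of $x(W)_e$ span $P_e\otimes K(\rho)$. Hence its values on any $\fp$--adic neighborhood of $1$ span as well.

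On a small such neighborhood, all the numbers $\rho(W)/W_e$ are units, by (P3). Lifting $x(W)$ to $\widetilde Y$ and rescaling by products of these units gives a bounded solution, as required.
\end{proof}

Each $L_e$ is a $\mu$--invariant lattice in $U_e$. Let $\Lambda_\cT\subset H_\cT$ be the lattice of solutions with all states in the $L_e$. Extending one vertex at a time, we see that $\Lambda_\cT$ maps onto $L_e$ for every edge meeting $\cT$, and onto $\Lambda_p$ for every $p\in\cT$.

\subsection{Gluing}

\begin{proof}[Proof of Theorem~\ref{T:closing}]
Call a nonempty finite list of positive elements of the lattices $\Lambda_p$ {\em balanced} if every $\mu^\Z$--orbit of states occurs equally often as an incoming and as an outgoing state. Given such a list, pair the outgoing states with incoming ones in the same orbit. This builds a finite cover of $Y$, a weight with values in $\mu^\Z$, and a vector $x\in C$ with $WTx=x$. On any component we then have $\rho(W)=1$. So we suppose that there is no balanced list, and derive a contradiction.

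For a function $\psi$ on states and a solution $h$ at a vertex, write
\[ \delta\psi(h)=\sum_{e\text{ outgoing}}\psi(h_e)-\sum_{e\text{ incoming}}\psi(h_e). \]
By Gordan's theorem of the alternative, for each integer $N\ge1$ there is a $\mu$--invariant real function $\psi_N$ on the positive lattice states such that $\delta\psi_N(h)>0$ for all positive $h\in\bigsqcup\Lambda_p$ of norm at most $N^2$.

We take a limit of these functions at scale $N$, keeping track of congruences. Let $\overline L_e$ be the profinite completion of $L_e$, and let $\mathcal X=\bigsqcup_e\Omega_e\times\overline L_e$. Regard a positive $\ell\in L_e$ as the point $(\ell/N,\ell)\in\mathcal X$, and give it mass $N^{-\dim U_e}$. The resulting measures $m_N$ are $\mu$--invariant and converge vaguely to Haar measure. We treat the positive solutions at vertices in the same way. On any compact set of these, $\delta\psi_N>0$ for large $N$.

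Put $O=\bigsqcup O_e\times\overline L_e$ and $\|\psi\|_N=\int_O|\psi|\,dm_N$. Let $\mathcal I$ be the space of continuous $\mu$--invariant functions on $\mathcal X$ with $\delta\psi=0$. Subtracting an element of $\mathcal I$ does not change $\delta\psi_N$. The seminorm $\|\cdot\|_N$ involves only finitely many values, so we may assume that $\psi_N$ minimizes it modulo $\mathcal I$. For large $N$ the minimum is not zero. Indeed, there are lattice solutions near a standard one, all their states lie in $\mu^\Z\cdot O$, and $\delta\psi_N$ is positive on them. After rescaling,
\begin{equation}\label{E:normalize}
1=\|\psi_N\|_N\le\|\psi_N-\psi\|_N\quad\text{for all }\psi\in\mathcal I.
\end{equation}

\medskip
\noindent{\em Step 1: the $\psi_N$ are uniformly bounded on compact sets.}
Fix $z\in\Omega_e$ and an end of $e$, and take $\cT$ from Lemma~\ref{L:tree}. Choose a continuous, compactly supported function $\phi\ge0$ on $H_\cT$ that is positive at the solution given there. Take its support so small that it consists of positive solutions, and that the state on each leg $e'\ne e$ stays in one translate of $O_{e'}$.

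The sum of $\delta\psi_N$ over the vertices of $\cT$ telescopes to a signed sum of values of $\psi_N$ on the legs. For $\ell\in L_e$ with $\ell/N$ near $z$, average this identity over the $h\in\Lambda_\cT$ with $h_e=\ell$, using weights proportional to $\phi(h/N)$. By $\mu$--invariance we obtain
\begin{equation}\label{E:smooth}
\psi_N(\ell)=\int_O\kappa_N(\ell,\ell')\,\psi_N(\ell')\,dm_N(\ell')\mp\mathcal E_N(\ell).
\end{equation}
Here $\mathcal E_N\ge0$ is the average of the sum of $\delta\psi_N$, and the sign is $-$ or $+$ according as $e$ enters or leaves $\cT$.

The kernels $\kappa_N$ converge uniformly to a continuous kernel $\kappa$. To see this, fix a leg $e'\ne e$. By Lemma~\ref{L:tree}(2), the image of $\Lambda_\cT$ in $L_e\times L_{e'}$ has finite index. The sum of $\phi(h/N)$ over the $h$ with $(h_e,h_{e'})=(\ell,\ell')$ is zero off this image. On the image, it is a Riemann sum for the integral of $\phi$ along a fiber of $H_\cT\to U_e\times U_{e'}$. Membership in the image is a continuous condition on the profinite coordinates. The normalizing sum, over the $h$ with $h_e=\ell$, is a Riemann sum for {\em every} $\ell$, by Lemma~\ref{L:lattice}, and its limiting integral is positive near $z$. The ratio of the two sums, divided by the mass of $\ell'$, therefore converges uniformly.

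By \eqref{E:normalize}, the integral in \eqref{E:smooth} is uniformly bounded. Using one end of $e$ bounds $\psi_N$ above near $z$, and using the other bounds it below.

\medskip
\noindent{\em Step 2: the integral of $\delta\psi_N$ over any compact set tends to zero.}
Fix a positive $h\in H_p$, and take $Y'$ from Lemma~\ref{L:submersion}. Choose a smooth compactly supported measure on $\mathcal M(Y')$ that is positive near a submersion point over $h$. Push it to $\bigsqcup H_p$ using all the vertices of $Y'$, and average over the action of $t\in[\mu^{-1/2},\mu^{1/2}]$ with respect to $dt/t$.

The resulting measure is supported on a compact set of positive solutions. It is absolutely continuous, because an analytic map on a connected manifold that is a submersion somewhere is a submersion almost everywhere. Its density is bounded below by a positive constant near $h$. Its incoming and outgoing marginals agree on each $\Omega_e/\mu^\Z$, because the states at the two ends of an edge of $Y'$ lie in the same $\R_+$--orbit.

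Given $\epsilon>0$, approximate this density in $L^1$ by a continuous function $\chi\ge0$ whose marginals differ by at most $\epsilon$ in $L^1$. We can keep $\chi$ supported in a fixed compact set of positive solutions, and at least a fixed positive constant on a fixed neighborhood of $h$. By Lemma~\ref{L:lattice}, the marginals of $\chi\,m_N$ are Riemann sums that converge uniformly to the marginals of $\chi$. Step 1 now gives
\[ \limsup_{N\to\infty}\int\chi\,\delta\psi_N\,dm_N\le c_1\epsilon, \]
with $c_1$ independent of $\epsilon$. Since $\delta\psi_N>0$, its integral over the neighborhood of $h$ tends to zero.

\medskip
\noindent{\em Step 3: passing to the limit.}
The maps $\Lambda_\cT\to\Lambda_p$ are onto, so the integral of $\mathcal E_N$ near $z$ is at most a constant times the integral of $\delta\psi_N$ over a compact set. By Step 2 it tends to zero. Pass to a subsequence along which the signed measures $\psi_Nm_N|_O$ converge weakly on the closure of $O$. Integrating $\kappa$ against the limit and using \eqref{E:smooth}, we get a continuous function $\psi$, defined over a neighborhood of $z$, such that $\int|\psi_N-\psi|\,dm_N\to0$ there.

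Haar measure has full support, so these local limits agree on overlaps. They define a continuous $\mu$--invariant function $\psi$ on $\mathcal X$. The maps $\Lambda_p\to L_e$ are onto, so $\int|\delta\psi_N-\delta\psi|\,dm_N\to0$ on compact sets. With Step 2 this gives $\delta\psi=0$. Thus $\psi\in\mathcal I$ and $\|\psi_N-\psi\|_N\to0$, which contradicts \eqref{E:normalize}.
\end{proof}

\section{Square-tiled fibers are virtually dense}

We can now prove the two theorems of the introduction, beginning with the second.

\medskip
\noindent{\bf Theorem~\ref{T:dense}.} {\em\TDense}

\begin{proof}
Fix a primitive integral class $\alpha_0$ in the cone on $F$. Take $M_1$, $u$ and $v$ from Proposition~\ref{P:one orbit}, and $M'$, $Y$ and $P$ from Proposition~\ref{P:factor}. Theorem~\ref{T:closing} gives a cover $Y'\to Y$ and integers $a_e$ such that, for the weight $W_e=\mu^{-a_e}$, the map $WT$ has spectral radius $1$ on the pullback of $P$. Let $M''\to M'$ be the corresponding cover. The pullback of $P$ is a subquotient of $E(M'')$.

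For every weight $W$ on $Y'$, the spectral radius of $WT$ on $E(M'')$ is a simple eigenvalue, by Lemma~\ref{L:spectrum}. The weights for which it is an eigenvalue on the subquotient therefore form an open and closed set. This set contains $W=1$, so it contains every weight. For our weight, the spectral radius on $E(M'')$ is thus $1$. By Lemma~\ref{L:spectrum} again, the integral class
\[ \alpha=v+a\in H^1(M'';\Z) \]
lies in the cone of $M''$ and satisfies $\fh(\alpha\log\mu)=1$. That is, $\fh(\alpha)=\log\mu$. Write $\alpha=k\alpha'$ with $\alpha'$ primitive. The connected section dual to $\alpha'$ then has stretch factor $\mu^k$.

It remains to locate the image of $\alpha$ in $F$. The class $a$ is dual to a combination of components of the preimage of $\Sigma$. By Corollary~\ref{C:surface}, its transfer to $M_1$ is a multiple of $u$. So for some $s\in\R$,
\[ \av\alpha=\av v+s(\alpha_0-m\av v)\in H^1(M;\R). \]
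By \eqref{E:average}, $\fh(\av\alpha)\le\log\mu$, so $\av\alpha$ is bounded away from $0$. Now let $\av v\to0$ with $m$ fixed, as Proposition~\ref{P:one orbit} allows. Then $|s|$ is bounded below, and the line through $\av\alpha$ converges to the line through $\alpha_0$. Both classes lie in $\cC$, so the corresponding points of $F$ converge. Rational points are dense in $F$, and the theorem follows.
\end{proof}

\noindent{\bf Theorem~\ref{T:main}.} {\em\TMain}

\begin{proof}
By \cite{Agol13}, the manifold has an orientable finite cover that fibers over the circle. Apply Theorem~\ref{T:dense} to a fibered face of this cover, and then apply Lemma~\ref{L:square}.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{T:dense} uses two properties of $\mu$. Its only other Galois conjugate is $\mu^{-1}$, so the two real embeddings of $K$ correspond to the two invariant foliations. And $1-\mu^{-1}$ is a unit, so the single trapped orbit introduces no denominators in Lemma~\ref{L:system}. We do not know which other algebraic numbers have a power that is a virtual stretch factor of every closed hyperbolic $3$--manifold.
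\end{remark}

\end{document}
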